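# Reconstruction on trees is PSPACE-hard

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the reconstruction problem for a finite Markov chain indexed by the binary tree: does the state of the root remain correlated with the far generations? We show that deciding this from the transition matrix is PSPACE-hard, even for rational matrices with strictly positive entries. Hence, unless P = PSPACE, no criterion checkable in polynomial time can replace the Kesten–Stigum bound for general chains. We also determine the complexity of the problem at finite depth. Approximating the total variation distance between the laws of a generation under two root states is PSPACE-complete, for every precision from constant to exponentially small. The lower bounds store a computation in the supports of the posterior distributions. The upper bound quantizes the likelihood vectors recursively.

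## 1 Introduction

The reconstruction problem goes back to the work of Kesten and Stigum [10] on multitype branching processes. It was later identified with the extremality problem for Gibbs measures on trees (see [4, 7]). It now plays a central role in phylogenetics [5], in the theory of spin glasses [12] and in community detection [17].

Let $P$ be a stochastic matrix on a finite set $Q$. The root of the infinite binary tree receives a state $q$. The two children of a vertex in state $q'$ receive independent states with law $P(q',\cdot)$. Let $\mu_q^h$ be the joint law of the $2^h$ states of generation $h$. The quantities of interest are

$$\Delta_h(q,q')=d_{TV}(\mu_q^h,\mu_{q'}^h),\qquad \Delta(q,q')=\lim_{h\to\infty}\Delta_h(q,q').$$

Reconstruction is *solvable* for $P$ if $\Delta(q,q')>0$ for some $q,q'$.

The Kesten–Stigum bound says that reconstruction is solvable when the second eigenvalue of $P$ has modulus larger than $1/\sqrt2$. The bound is sharp for symmetric two-state chains [4, 7], but on regular trees it is not sharp in general [14, 16]. Its sharpness for Potts models is studied in [20, 17]. Finding a criterion valid for a general matrix is a long-standing open problem (see the survey [15]).

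**Remark 1.1.** (a) In practice one iterates the recursion satisfied by the law of the posterior of the root. This is done by a particle method in [12], and rigorously, with finite approximations of that law, in [2]. Neither method comes with a polynomial bound on its running time for general $P$.

(b) Several neighbouring complexity results are known. For hidden Markov models on words, Kiefer [11] proves that approximating the total variation distance to exponentially small error is #P-hard and in PSPACE. For probabilistic context-free grammars, the exact distance is undecidable [6]. For structured probabilistic circuits, [3] gives a randomized approximation scheme, whose cost in our setting would be polynomial in the number $2^h$ of leaves. The circuit complexity of estimating the root from *given* leaves, for a fixed chain, is studied in [13]. We know of no earlier hardness result for deciding reconstruction itself.

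We prove that deciding reconstruction is PSPACE-hard (Theorem 4.1), and that approximating $\Delta_h$, with $h$ given in unary, is PSPACE-complete (Theorem 5.1). In both results the matrix, including its size, is part of the input.

*The method.* The law of the posterior evolves by a quadratic map. Arora, Rabani and Vazirani [1] showed that quadratic dynamical systems can simulate polynomial space when the rule combining two individuals may be an arbitrary efficient computation. Here the rule is Bayes' formula, and a vertex holds only logarithmically many bits.

We therefore store a long statement in the *support of the posterior*. To draw a conclusion from two statements, a vertex emits a rare signal, which a much more frequent noise normally imitates. The imitation fails precisely when two subtrees certify the premises. Exponentially many trials then reveal the valid conclusions, while the masked signals leak very little. This evaluates a quantified Boolean formula at finite depth.

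To pass to the infinite tree, we feed the output of this device back into its input. The feedback uses a variant of the polarization method of Sahai and Vadhan [19]. Channels that hide a state from each single descendant were used on trees in [14, 16].

Section 2 collects some elementary facts. The finite-depth construction is given in Section 3, and the infinite tree is treated in Section 4. Section 5 contains the upper bound and an application to grammars. The proof of one lemma is deferred to the appendix.

**Notations.** We write $[m]=\{1,\dots,m\}$ and $d_{TV}(\mu,\mu')=\frac12\sum|\mu-\mu'|$. We set $d_H^2(\mu,\mu')=\sum(\sqrt\mu-\sqrt{\mu'})^2$. Rational numbers are encoded in binary.

## 2 Background on reconstruction

The laws $\mu_q^h$ satisfy

$$\mu_q^{h+1}=\Big(\sum_{q'}P(q,q')\mu_{q'}^h\Big)^{\otimes2}.\tag{1}$$

We use the following standard facts.

- Total variation does not increase under a Markov kernel. Thus $\Delta_h$ is non-increasing in $h$, and its limit $\Delta$ satisfies the triangle inequality.

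- Total variation is jointly convex and subadditive under products. Hence, for every coupling $(X,X')$ of $P(q,\cdot)$ and $P(q',\cdot)$,
$$\Delta(q,q')\le 2\,\mathbb E\,\Delta(X,X').\tag{2}$$

- We have $d_{TV}\le d_H$, and $d_H^2$ is subadditive under products. For $a,b\ge0$, not both zero,
$$(\sqrt a-\sqrt b)^2\le\min\Big\{|a-b|,\ \frac{(a-b)^2}{a+b}\Big\}.\tag{3}$$

- Deciding the truth of a fully quantified Boolean formula in prenex 3-CNF is PSPACE-complete [21].

**Definition 2.1.** A *layered chain of height $H$* has disjoint sets of states $Q_H,\dots,Q_0$, with transitions from $Q_t$ to $Q_{t-1}$ only. The elements of $Q_H$ are its *inputs*. It is run on the binary tree of height $H$, and its *output* is the list of the states of the leaves.

## 3 Evaluation of a formula at finite depth

Fix a prenex 3-CNF formula $\Phi$ with $n\ge3$ variables, all quantified. Put

$$m=n+1,\qquad \ell=n+2,\qquad R=2^\ell,$$

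so that $R\ge32$ and $R\ge4m$.

### 3.1 The construction

*Statements and labels.* We define functions $F_1,\dots,F_L:\{0,1\}^n\to\{0,1\}$ by $F_1=1$ and

$$F_i(u)=f_i\big(u,F_{i-1}(u^{(1)}),F_{i-1}(u^{(2)})\big),\qquad i\ge2 .$$

There is first one level for each clause $C$, with $u^{(1)}=u^{(2)}=u$ and $f_i(u,b_1,b_2)=b_1\wedge C(u)$. There is then one level for each quantifier, from the innermost to the outermost. At such a level, $u^{(1)}$ and $u^{(2)}$ are obtained by setting the quantified variable to $0$ and to $1$, and $f_i$ is $b_1\vee b_2$ or $b_1\wedge b_2$ according to the quantifier. Thus $F_L$ is constant and equal to the truth value of $\Phi$. At level 1 we take $u^{(1)}=u^{(2)}=u$ and $f_1=1$.

A *statement* is a string $x=(u,b)\in\{0,1\}^m$. It is *true at level* $i\ge1$ if $b=F_i(u)$. All statements are declared true at level 0.

A *label* is a string $\lambda=(u,b_1,b_2)\in\{0,1\}^\ell$. At level $i$, its *conclusion* and its two *premises* are

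$$c_0(\lambda)=(u,f_i(u,b_1,b_2)),\qquad c_r(\lambda)=(u^{(r)},b_r),\quad r=1,2 .$$

Put $\nu_1=4$ and $\nu_i=1$ for $i\ge2$. The definitions give the following property.

> **(P)** At most four labels have a given conclusion $x$. The number of those whose two premises are true at level $i-1$ is $\nu_i$ if $x$ is true at level $i$, and is $0$ otherwise.

An *index* is a pair $\theta=(j,\beta)\in I:=[m]\times\{0,1\}$. It *agrees* with $x$ if $x_j=\beta$. Exactly half of the indices agree with any given statement.

*Parameters.* Set

$$\pi=R^{-6(L+1)},\qquad \rho=2^{-(\ell+3)^2}\pi^3,\qquad p=\tfrac12\big(2\rho(1-\rho)\big)^{\ell+2}.$$

Let $M$ be the least power of two with $M\ge R^2p^{-2}\pi^{-4}$, and let $\eta_i=2R/(\nu_iMp\pi)$. Then $\eta_i\le\frac12$ and

$$M\eta_ip=\frac{2R}{\nu_i\pi},\qquad M\eta_i^2\le4\pi^2.\tag{4}$$

*Sources and probes.* For $0\le i\le L$ we build a layered chain with inputs $I$, called the *source of level $i$*.

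The source of level 0 has height one. On input $\theta$, each of its two leaves shows $\theta$ with probability $\pi$, and a blank otherwise.

For $i\ge1$, the source copies its input $\theta$ for $\log_2M-1$ generations. Each of the $M$ vertices of the next generation is the root of a *probe*. A probe works as follows, depths being counted from its root.

1. The root is *active*. It draws three independent variables: $\xi\sim\mathrm{Bernoulli}(\eta_i)$, $\kappa$ uniform on $\{1,2\}$, and $J$ uniform on $[m]$. The active vertices of the probe inherit $\theta,\xi,\kappa,J$.

2. Each active vertex of depth less than $\ell$ draws a uniform bit, its *mark*. Each of its children is active with probability $\rho$, and *idle* otherwise.

3. An active vertex of depth $\ell$ is a *fork*. The $\ell$ marks on the path to it form its label $\lambda$. Both children of a fork are active, and each draws as its mark a uniform *role* $r\in\{1,2\}$.

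4. Each child of a vertex with role $r$ is active with probability $\rho$, and idle otherwise. If it is active, it is the root of a source of level $i-1$, whose input is chosen as follows. Say that the fork *signals* if $\xi=1$ and $\theta$ agrees with $c_0(\lambda)$.
   - If $r=\kappa$ and the fork does not signal, the input is $(J,1-c_r(\lambda)_J)$.
   - In all other cases, the input is a fresh uniform index.

An idle child of an active vertex stores its own height and the mark of its parent. This pair is copied unchanged down to the leaves. Consequently, **the output determines which vertices are active, and the mark of every active vertex that has an idle child.**

A vertex does not need to remember the whole label. The bit of $c_0(\lambda)$ tested by $\theta$ depends on at most five bits of $\lambda$, and $c_\kappa(\lambda)_J$ depends on at most one. The positions of these bits are known at the root of the probe, so it suffices to store six bits. The parameters have polynomially many digits. Hence the height, the number of states and the construction time are polynomial in the size of $\Phi$.

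The *skeleton* of a probe consists of its active vertices of depth at most $\ell+2$, with the marks drawn in steps 2 and 3. It is independent of $(\theta,\xi,\kappa,J)$. It is *regular* if:

- there is exactly one active vertex at each depth up to $\ell$;
- the two children of the fork have different roles;
- each of these two children has exactly one active child.

This has probability $p$. Given that it happens, the label is uniform.

*The last layers.* Let $x^*=(0^n,1)$, which is true at level $L$ exactly when $\Phi$ is true. The final chain has two inputs $e_0,e_1$. By copying, it produces $M'=R\pi^{-3}$ independent sources of level $L$. Under $e_0$, each receives a uniform index disagreeing with $x^*$. Under $e_1$, each receives such an index with probability $1-\pi^2$, and a uniform element of $I$ with probability $\pi^2$.

### 3.2 The error analysis

**Theorem 3.1.** *The layered chain above has the following properties.*

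*(a) If $\Phi$ is true, some set of outputs has probability $0$ under $e_0$ and at least $1-R^{-2}$ under $e_1$.*

*(b) If $\Phi$ is false, the two output laws are at total variation distance at most $R^{-2}$.*

The proof rests on two lemmas. Put $\varepsilon_i=R^{6i}\pi$, so that $\pi\le\varepsilon_i\le R^{-6}$ for $0\le i\le L$.

We first define when a source *certifies* a statement $x$. At level 0, this means that some leaf shows an index agreeing with $x$. At level $i\ge1$, it means that some probe satisfies three conditions: it is regular, its label $\lambda$ has conclusion $x$, and for $r=1,2$ the source below role $r$ certifies $c_r(\lambda)$. In a regular probe every marked vertex has an idle child, so certification is determined by the output.

**Lemma 3.2.** *A source of level $i$ never certifies a statement that disagrees with its input. If $x$ is true at level $i$ and the input is uniform, the source certifies $x$ with probability at least $(1-\varepsilon_i)\pi$.*

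**Proof.** Both claims hold at level 0, where the probability is $\pi-\pi^2/2$. Assume them at level $i-1$, and write $\varepsilon=\varepsilon_{i-1}$.

Suppose that $\theta$ disagrees with $x$. A fork with conclusion $x$ then does not signal. In a regular probe, the source below role $\kappa$ therefore receives an index disagreeing with $c_\kappa(\lambda)$, and cannot certify that premise.

Suppose that $x$ is true and $\theta$ agrees with $x$. Consider the case $\xi=1$ and use (P). Each probe satisfies the three conditions with probability at least

$$w=\eta_i\,p\,\frac{\nu_i}{R}(1-\varepsilon)^2\pi^2 .$$

By (4), $Mw=2(1-\varepsilon)^2\pi$. Under a uniform input, the probability of certifying $x$ is thus at least

$$\tfrac12\big(Mw-\tfrac12(Mw)^2\big)\ge(1-\varepsilon)^2\pi-\pi^2\ge(1-3\varepsilon)\pi\ge(1-\varepsilon_i)\pi.\qquad\square$$

The second lemma says that the observer learns almost nothing else, even when all marks are disclosed. The *record* of a source of level 0 is its output. The record of a probe is its skeleton together with the records of the sources attached to it. The record of a source of level $i\ge1$ is the list of the records of its $M$ probes. The output is a function of the record.

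Let $\mathbb P^i_\theta$ be the law of the record on input $\theta$, and let $\bar{\mathbb P}^i$ be the average of these laws over $I$. Define

$$a_x(t)=\frac{\sum_{\theta\text{ disagreeing with }x}\mathbb P^i_\theta(t)}{\sum_{\theta\in I}\mathbb P^i_\theta(t)} .$$

This is the posterior probability that a uniform input disagrees with $x$. Put $\alpha=1/(32m)$.

**Lemma 3.3.** *For $0\le i\le L$ and every statement $x$,*

$$\bar{\mathbb P}^i(a_x=0)\le\big(\mathbf 1_{\{x\text{ true at level }i\}}+\varepsilon_i\big)\pi,\qquad \bar{\mathbb P}^i(0<a_x<\alpha)\le\varepsilon_i\pi .$$

This lemma is proved in the appendix.

**Proof of Theorem 3.1.** (a) Consider the event that one of the $M'$ sources certifies $x^*$. By Lemma 3.2, it is impossible under $e_0$. Under $e_1$, each source certifies $x^*$ with probability at least $\pi^3/2$. The event thus has probability at least $1-e^{-R/2}\ge1-R^{-2}$.

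(b) Let $A=2a_{x^*}\in[0,2]$. With respect to $\bar{\mathbb P}^L$, the record of one source has density $A$ under $e_0$, and density $(1-\pi^2)A+\pi^2$ under $e_1$.

Use the second bound in (3) where $a_{x^*}\ge\alpha$, and the first bound elsewhere. Since $x^*$ is false, Lemma 3.3 shows that the squared Hellinger distance for one source is at most $\pi^4/(2\alpha)+2\varepsilon_L\pi^3$. For the $M'$ independent sources it is at most

$$16mR\pi+2R^{-5}\le R^{-4}.$$

The result follows from $d_{TV}\le d_H$, since the output is a function of the records. $\square$

## 4 Reconstruction on the infinite tree

The following theorem is our main result.

**Theorem 4.1.** *From $\Phi$ one can compute in polynomial time a rational stochastic matrix with strictly positive entries such that*

$$\max_{q,q'}\Delta(q,q')\ge0.99\quad\text{if $\Phi$ is true},\qquad \max_{q,q'}\Delta(q,q')=0\quad\text{if $\Phi$ is false}.$$

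*In particular, deciding whether reconstruction is solvable on the binary tree is PSPACE-hard.*

**Remark 4.1.** (a) Unless NP = PSPACE, neither solvability nor non-solvability has, in general, short certificates that can be checked in polynomial time.

(b) The theorem is a lower bound. We prove no upper bound for the infinite tree, and we do not know whether this problem is decidable.

### 4.1 The transition matrix

*Binary outputs.* Let the chain of Theorem 3.1 have height $H_1$, and number its output symbols $1,\dots,s$. Choose the least $b$ with $2^b\ge50s^22^{H_1}$. Copy each symbol $\sigma$ for $b-1$ generations. Let each of its $2^b$ descendants in the next generation be $1$ with probability $\sigma/s$, and $0$ otherwise.

By Chebyshev's inequality, the empirical frequency determines $\sigma$ except with probability $s^22^{-b}$. We obtain a layered chain with binary outputs, of some height $H_0\ge9$. If $\Phi$ is true, its input can be decoded with error at most $1/25$ under each input. If $\Phi$ is false, its output laws are at distance at most $1/64$.

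*Squaring stages.* Given a layered chain with inputs $y_0,y_1$, we add seven layers on top, with new inputs $y_0',y_1'$. The new input is copied so as to produce 64 independent pairs of siblings in the seventh generation.

- Under $y_0'$, the parent of each pair draws a uniform bit $\beta$, and both siblings receive $y_\beta$.
- Under $y_1'$, the siblings receive independent uniform elements of $\{y_0,y_1\}$.

For any two laws $\mu_0,\mu_1$ we have

$$\tfrac12(\mu_0^{\otimes2}+\mu_1^{\otimes2})-\big(\tfrac12(\mu_0+\mu_1)\big)^{\otimes2}=\tfrac14(\mu_0-\mu_1)^{\otimes2}.$$

Hence, however the chain is continued below its outputs,

$$32\,\Delta(y_0',y_1')\le\big(32\,\Delta(y_0,y_1)\big)^2.\tag{5}$$

Suppose that $y_0,y_1$ can be decoded with error at most $1/25$. The two decoded values in a pair differ with probability at most $0.08$ under $y_0'$, and at least $0.42$ under $y_1'$. Answer $1$ when at least 16 pairs differ. By Hoeffding's inequality [8], the error is at most $\exp(-128\cdot0.17^2)<1/25$. This decoder answers $0$ on the all-zero output.

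We apply $H_0$ squaring stages. The result is a layered chain $G$ of height $H=8H_0\ge72$, with two inputs $g_0,g_1$.

*Feedback.* Put $k=6H$ and $\gamma=2^{-2H}$. Introduce a background state $\circ$ and carrier states $w_0,\dots,w_{k-1}$. Identify the output symbol $0$ of $G$ with $\circ$, and the symbol $1$ with $w_0$. The matrix $P$ consists of the transitions of $G$ and the following ones.

| From | With probability $\gamma$ | With probability $1-\gamma$ |
|---|---|---|
| $\circ$ | $g_0$ | $\circ$ |
| $w_t$, $t<k-1$ | $g_0$ | $w_{t+1}$ |
| $w_{k-1}$ | $g_1$ | $\circ$ |

A carrier thus behaves like the background, except that the copies of $G$ started $k$ generations later receive the input $g_1$.

Finally, let $U$ be the matrix with uniform rows, and set

$$P'=(1-\tau)P+\tau U,\qquad \tau=2^{-11H}.$$

This is the matrix of Theorem 4.1. We view $P'$ as $P$ with an independent *reset*, of probability $\tau$, at each vertex.

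### 4.2 Proof of Theorem 4.1

**The case where $\Phi$ is false.** We first work with $P$. Put $d=\Delta(w_0,\circ)$. Applying (2) along the rows of the table gives

$$\Delta(w_t,\circ)\le2^{k-t}\Delta(g_0,g_1),\qquad 0\le t<k.\tag{6}$$

All vertices $H_0$ generations below $e_0$ or $e_1$ have their states in $\{\circ,w_0\}$. Therefore

$$\Delta(e_0,e_1)\le\min\{1/64,\ 2^{H_0}d\}.$$

Combining this with (5) and (6), we obtain

$$d\le2^k\big(32\,\Delta(e_0,e_1)\big)^{2^{H_0}}\le2^k\,2^{1-2^{H_0}}\,2^{H_0+5}d=2^{49H_0+6-2^{H_0}}d .$$

The exponent is negative because $H_0\ge9$, so $d=0$. It follows that $\Delta(g_0,g_1)=0$, and then $\Delta(w_t,\circ)=0$ for every $t$.

It remains to treat the states of $G$. Let $D=\max_q\Delta(q,\circ)$, and let $D_t$ be the same maximum over layer $t$ of $G$. Then $D_0=0$. By (2) and the triangle inequality, $D_t\le2(D_{t-1}+\gamma D)$. Thus $D\le2^{H+1}\gamma D$, which forces $D=0$. So $\Delta$ vanishes identically for $P$.

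The laws $\mu_q^h$ for $P'$ are obtained from those for $P$ by a Markov kernel that does not depend on $q$. This follows from (1) by induction on $h$. Apply the kernel of depth $h$ to each half of generation $h+1$. Then, independently with probability $\tau$, replace each half by a sample generated under $P'$ from a uniform state. Hence $\Delta$ also vanishes identically for $P'$.

**The case where $\Phi$ is true.** We work with $P'$. Let $\varphi$ be the decoder of $G$. It has error at most $1/25$ and answers $0$ on the all-zero output.

We construct, for each $r\ge0$, a Boolean function $\psi_r$ of generation $r(H+k)$ such that

$$\mathbb P_{w_0}(\psi_r=0)\le\frac{2^{-H}}{40},\qquad \mathbb P_q(\psi_r=1)\le\frac{2^{-3H}}{20}\quad\text{for all }q\ne w_0.\tag{7}$$

Here the subscript is the state of the root. Since $\Delta_h$ is monotone, (7) implies $\Delta(w_0,\circ)\ge0.99$. For $r=0$ we take the indicator of $w_0$. Assume that $\psi_r$ has been constructed.

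*Step 1.* For a vertex $v$, apply $\psi_r$ below each of its descendants at distance $H$. Then apply $\varphi$ to the resulting bits, and call the answer $\chi(v)$.

Suppose that $v$ has state $g_\beta$. By a union bound over resets and errors of $\psi_r$,

$$\mathbb P(\chi(v)\ne\beta)\le\tfrac1{25}+\tfrac1{40}+2^{H+1}\tau\le\tfrac1{10}.$$

Suppose that $v$ has any other state. In the absence of resets, none of its descendants at distance $H$ has state $w_0$. Hence

$$\mathbb P(\chi(v)=1)\le2^H\frac{2^{-3H}}{20}+2^{H+1}\tau\le\frac\gamma{10}.$$

*Step 2.* Put $T=\gamma2^k=2^{4H}$. Set $\psi_{r+1}=1$ when at least $T/2$ vertices $v$ of generation $k$ have $\chi(v)=1$.

A reset occurs in the first $k$ generations with probability at most $2^{k+1}\tau\le1/T$. Condition on the absence of such resets and on the states of generation $k-1$. The variables $\chi(v)$ are then independent.

If the root is not in state $w_0$, generation $k-1$ contains no $w_{k-1}$. Each vertex $v$ of generation $k$ then has state $g_1$ with probability $0$, and state $g_0$ with probability at most $\gamma$. So $\chi(v)=1$ with probability at most $\gamma/5$. By Chebyshev's inequality, $\psi_{r+1}=1$ with probability at most $3/T$. Including resets, the error is at most $4/T\le2^{-3H}/20$.

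If the root is in state $w_0$, consider the fraction of generation $k-1$ that is not in state $w_{k-1}$. Given no reset, its mean is at most $k\gamma$, so it exceeds $1/9$ with probability at most $9k\gamma$. When it does not exceed $1/9$, the count has conditional mean at least $\frac89\cdot\frac9{10}T=0.8\,T$, and variance at most its mean. It is then below $T/2$ with probability at most $9/T$. The total error is at most

$$9k\gamma+10/T\le2^{-H}/40 .$$

This proves (7) for $r+1$. $\square$

## 5 Computation of the distance at finite depth

### 5.1 The quantized recursion

**Theorem 5.1.** *Given a rational stochastic matrix $P$, two states $q,q'$, and integers $h,b$ in unary, one can compute $\Delta_h(q,q')$ within $2^{-b}$ in polynomial space. For every fixed $\varepsilon\in(0,\frac12)$, distinguishing $\Delta_h(q,q')\le\varepsilon$ from $\Delta_h(q,q')\ge1-\varepsilon$ is PSPACE-complete.*

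The algorithm projects onto a finite grid after each step and propagates the weights of the grid points. This is the scheme of recursive marginal quantization [18]; see [2] for related approximations on trees. As in [11], the grid consists of floating-point vectors.

**Proof.** Hardness follows from Theorem 3.1. Make the output states absorbing, and add dummy variables to $\Phi$ until $R^{-2}\le\varepsilon$.

For a configuration $t$ of generation $i$, let $\Lambda_i(t)=(\mu_v^i(t))_{v\in Q}$. If $t'$ and $t''$ are the two halves of $t$, then (1) gives

$$\Lambda_i(t)=\Psi\big(\Lambda_{i-1}(t'),\Lambda_{i-1}(t'')\big),\qquad \Psi(y',y'')_v=(Py')_v(Py'')_v .$$

Put $\delta=2^{-h-b-2}$. The map $\Psi$ uses only sums and products of nonnegative numbers. Evaluate it in floating-point arithmetic, rounding down, with mantissas of polynomial length. This gives a map $\widehat\Psi$ with $(1-\delta)\Psi\le\widehat\Psi\le\Psi$ coordinatewise (see [9]).

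Define $\widehat\Lambda_i$ by the same recursion with $\widehat\Psi$ in place of $\Psi$, starting from $\widehat\Lambda_0=\Lambda_0$. By induction,

$$(1-\delta)^{2^i-1}\Lambda_i\le\widehat\Lambda_i\le\Lambda_i.\tag{8}$$

Let $p_{\min}$ be the least positive entry of $P$. For $i\le h$, every nonzero coordinate of $\widehat\Lambda_i$ lies between $(p_{\min}^2/2)^{2^h}$ and $1$. The exponents thus have polynomially many digits. All these vectors belong to a grid $\Gamma$ whose points have encodings of polynomial length.

The weights $W_i(v,y)=\mu_v^i(\widehat\Lambda_i=y)$ satisfy

$$W_{i+1}(v,y)=\sum_{v',v''}\ \sum_{\widehat\Psi(y',y'')=y}P(v,v')P(v,v'')\,W_i(v',y')\,W_i(v'',y'').$$

We evaluate this recursion depth first, truncating each summand to $B$ binary digits. The recursion has depth $h$, and each call stores polynomially many bits.

Let $E_i$ be the largest $\ell^1$ error among the computed vectors $W_i(v,\cdot)$. Then $E_0=0$ and $E_{i+1}\le2E_i+|Q|^2|\Gamma|^22^{-B}$. A polynomial value of $B$ gives $E_h\le2^{-b-2}$.

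Finally, let $\mathcal A=\{t:\widehat\Lambda_h(t)_q\ge\widehat\Lambda_h(t)_{q'}\}$. Summing the computed weights gives $\mu_q^h(\mathcal A)-\mu_{q'}^h(\mathcal A)$ within $2^{-b-1}$. On the symmetric difference between $\mathcal A$ and $\{\mu_q^h\ge\mu_{q'}^h\}$, inequality (8) gives

$$|\mu_q^h-\mu_{q'}^h|\le2^h\delta\,(\mu_q^h+\mu_{q'}^h).$$

Hence $\mu_q^h(\mathcal A)-\mu_{q'}^h(\mathcal A)$ is within $2^{h+1}\delta=2^{-b-1}$ of $\Delta_h(q,q')$. $\square$

### 5.2 Application to probabilistic grammars

**Corollary 5.2.** *It is PSPACE-hard to approximate, within any fixed error smaller than $\frac12$, the total variation distance between the word distributions of two probabilistic context-free grammars. This holds even for non-recursive grammars.*

**Proof.** A layered chain is a non-recursive grammar. Its terminals are the elements of $Q_0$, and its rules are $q\to q'q''$ with probability $P(q,q')P(q,q'')$. Take $e_0$ and $e_1$ as start symbols and apply Theorem 3.1, with enough dummy variables. $\square$

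The corollary does not close the gap between #P and PSPACE left in [11] for hidden Markov models on words. Our probes need branching, so that a vertex can keep its input while the lower levels are tested.

## Appendix

We first prove an elementary estimate on products of independent random variables.

**Lemma A.** *Let $r_1,\dots,r_M$ be i.i.d. and nonnegative. Suppose that $\mathbb Er_1=1+\zeta$ with $M|\zeta|\le1$, and that $\mathbb E(\sqrt{r_1}-1)^2\le V$. Then $Y=r_1\cdots r_M$ satisfies*

$$\mathbb P\big(Y\notin[\tfrac14,4]\big)\le4(MV+M^2\zeta^2).$$

**Proof.** We have $\mathbb E\sqrt{r_1}\ge1+(\zeta-V)/2$. By Bernoulli's inequality, $\mathbb E\sqrt Y\ge1+M(\zeta-V)/2$. Also $\mathbb EY\le e^{M\zeta}\le1+M\zeta+M^2\zeta^2$. Hence

$$\mathbb E(\sqrt Y-1)^2\le MV+M^2\zeta^2 .$$

If $Y\notin[\frac14,4]$, then $|\sqrt Y-1|\ge\frac12$, and Markov's inequality concludes. $\square$

**Proof of Lemma 3.3.** At level 0, $a_x$ takes its values in $\{0,\frac12,1\}$, and it vanishes with probability $\pi-\pi^2/2$. So the lemma holds.

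Assume it at level $i-1$. Write $\varepsilon=\varepsilon_{i-1}$, $\eta=\eta_i$ and $z_x=\bar{\mathbb P}^{i-1}(a_x=0)\le2\pi$. We proceed in three steps.

*Step 1: the law of one probe.* On input $\theta$, the record of a probe has law

$$K_\theta=(1-\eta)N+\eta S_\theta,$$

where $N$ and $S_\theta$ are its laws given $\xi=0$ and $\xi=1$. The law $N$ does not depend on $\theta$. We distinguish three kinds of skeletons.

(i) *Regular skeletons.* Let $t_r$ be the record of the source below role $r$. Let $B$ be the measure that gives each regular skeleton its probability and makes $t_1,t_2$ independent with law $\bar{\mathbb P}^{i-1}$. Its total mass is $p$.

A source whose input is uniform among the indices disagreeing with $x$ has density $2a_x$ with respect to $\bar{\mathbb P}^{i-1}$. Averaging over $\kappa$, we obtain

$$\frac{dN}{dB}=A:=a_{c_1(\lambda)}(t_1)+a_{c_2(\lambda)}(t_2),\qquad 
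\frac{dS_\theta}{dB}=\begin{cases}1&\text{if $\theta$ agrees with }c_0(\lambda),\\ A&\text{otherwise.}\end{cases}\tag{9}$$

Note that $|1-A|\le1$. Call a record *decisive* if its skeleton is regular and $A=0$. On decisive records,

$$K_\theta=\eta\,\mathbf 1_{\{\theta\text{ agrees with }c_0(\lambda)\}}\,B.\tag{10}$$

Therefore, by (4),

$$M\,K_\theta(\text{decisive})\le M\eta p\,(2\pi)^2\le8R\pi.\tag{11}$$

If $0<A<\alpha$, both terms of $A$ are smaller than $\alpha$ and at least one is positive. The induction hypothesis gives

$$B(0<A<\alpha)\le p\,(4\varepsilon\pi^2+\varepsilon^2\pi^2)\le5p\varepsilon\pi^2.\tag{12}$$

(ii) *Harmless skeletons.* These are the skeletons in which at most one fork has a source below it, and one of the two roles has no source below it.

Given such a skeleton, let $B'$ be the law obtained by giving all its sources independent uniform inputs. With probability at least $\frac12$, the role $\kappa$ has no source, so conditionally $N\ge B'/2$. The conditional law $S_\theta$ equals either $B'$ or $N$. Hence $S_\theta\le2N$ on these skeletons.

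(iii) *Exceptional skeletons.* These are all the others. We claim that each of them requires at least $\ell+3$ successful activations of probability $\rho$.

Two forks with sources below them require at least $\ell+1$ activations down to depth $\ell$, and two more at depth $\ell+2$. In the remaining case, a single fork has sources below both roles. The skeleton then strictly contains a regular one, which already uses $\ell+2$ activations. This proves the claim.

There are fewer than $2^{\ell+3}$ possible activations, and $p\ge\rho^{\ell+2}$. Thus exceptional skeletons have total probability at most

$$(2^{\ell+3}\rho)^{\ell+3}=\pi^3\rho^{\ell+2}\le\pi^3p.\tag{13}$$

*Step 2: the information in non-decisive records.* For two inputs $\theta,\theta'$, put

$$V=\sum_{\omega\text{ not decisive}}\Big(\sqrt{K_\theta(\omega)}-\sqrt{K_{\theta'}(\omega)}\Big)^2 .$$

By (3) and $\eta\le\frac12$, each summand is at most $\eta|S_\theta-S_{\theta'}|$. Where $N>0$, it is also at most $\eta^2(S_\theta-S_{\theta'})^2/N$.

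The second bound gives $\eta^2/\alpha$ for the regular records with $A\ge\alpha$, and $4\eta^2$ for the harmless ones. By (12) and (13), the first bound gives $5\eta p\varepsilon\pi^2$ for the regular records with $0<A<\alpha$, and $2\eta p\pi^3$ for the exceptional ones. Using (4), $\pi\le\varepsilon$ and $4m\le R$, we get

$$MV\le4\pi^2(32m+4)+10R\varepsilon\pi+4R\pi^2\le48R\varepsilon\pi.\tag{14}$$

Fix the true input $\theta$. Under $K_\theta$, define $r=1$ on decisive records, and $r=K_{\theta'}/K_\theta$ on the others. Then $\mathbb E(\sqrt r-1)^2\le V$, and

$$\mathbb Er-1=K_\theta(\text{decisive})-K_{\theta'}(\text{decisive})-K_{\theta'}(\text{not decisive and }K_\theta=0).$$

The last probability is at most $V$. By (11) and (14), $M|\mathbb Er-1|\le56R\pi\le1$.

Let $Y_{\theta'}$ be the product of the variables $r$ over the $M$ probes. Let $\mathcal E$ be the event that $Y_{\theta'}\notin[\frac14,4]$ for some $\theta'\in I$. By Lemma A and a union bound,

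$$\mathbb P^i_\theta(\mathcal E)\le8m\big(48R\varepsilon\pi+(56R\pi)^2\big)\le6280\,R^3\varepsilon\pi.\tag{15}$$

*Step 3: the posterior.* By (10), the likelihood ratio of the whole record is

$$\frac{\mathbb P^i_{\theta'}}{\mathbb P^i_\theta}=Y_{\theta'}\;\mathbf 1_{\{\theta'\text{ agrees with the conclusions of all decisive probes}\}} .$$

Outside $\mathcal E$, every nonzero posterior weight is therefore at least $\frac{1/4}{4\cdot2m}=\alpha$. So $0<a_x<\alpha$ implies $\mathcal E$. Since $6280R^3\le R^6$, averaging (15) over $\theta$ proves the second inequality of the lemma.

Now suppose that $a_x=0$ and that $\mathcal E$ does not occur. There is at least one decisive probe, since otherwise all posterior weights are positive. If there is exactly one, its conclusion must be $x$: for any other conclusion, some index agrees with it and disagrees with $x$.

By (11), two or more decisive probes occur with probability at most $32R^2\pi^2$. Under a uniform input, (10), (4) and (P) show that the expected number of decisive probes with conclusion $x$ is

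$$\frac{M\eta p}{2R}\sum_{\lambda:\,c_0(\lambda)=x}z_{c_1(\lambda)}z_{c_2(\lambda)}\le\big(\mathbf 1_{\{x\text{ true at level }i\}}+12\varepsilon\big)\pi .$$

Here each product is at most $(1+3\varepsilon)\pi^2$ if both premises are true, and at most $3\varepsilon\pi^2$ otherwise. Adding the three contributions gives

$$\bar{\mathbb P}^i(a_x=0)\le\mathbf 1_{\{x\text{ true at level }i\}}\,\pi+(6280R^3+32R^2+12)\,\varepsilon\pi .$$

Since $R\ge32$, the last term is at most $R^6\varepsilon\pi=\varepsilon_i\pi$. This completes the induction. $\square$
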